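# O'Grady's L Conjecture and the fixed loci of antisymplectic involutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X,L)$ be a general polarized hyperkähler manifold of $K3^{[n]}$-type, of square 2 and divisibility 1. We prove in every dimension that $|L|$ defines a morphism of degree 2 onto its image, as O'Grady conjectured in 2005. The proof degenerates $X$ to a symmetric product. The same method determines, in divisibility 1, exactly when the general polarization of $K3^{[n]}$-type or $\mathrm{Kum}^n$-type is very ample. We also prove the conjecture of Flapan, Macrì, O'Grady and Saccà that the positive fixed component of the involution attached to a polarization of square 2 has ample canonical bundle.

## 1. Introduction

We work over $\mathbb C$, with $n\ge2$. A polarization $L$ is a primitive ample line bundle. Its *square* is its Beauville–Bogomolov square $q(L)$, and its *divisibility* is the positive generator of $q(L,H^2(X,\mathbb Z))$. "General" refers to a dense Zariski open subset of the moduli space.

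Let $(X,L)$ be of $K3^{[n]}$-type with $q(L)=2$, and put $\lambda=c_1(L)$. The divisibility is 1 or 2, and it can be 2 only if $4\mid n$. There is a unique involution $\tau$ of $X$ acting on $H^2$ by $x\mapsto -x+q(x,\lambda)\lambda$. It lifts to $L$ so as to act trivially on $H^0(X,L)$. Let $F_\pm$ be the set of fixed points at which this lift acts on the fibre of $L$ by $\pm1$. Then $F_+$ is a nonempty connected Lagrangian submanifold. So is $F_-$ in divisibility 2, while $F_-=\emptyset$ in divisibility 1. For these facts see [FMOS1] and [FMOS2, §1.1].

### The L Conjecture

O'Grady's L Conjecture [OG, Conj. 1.2] predicts that for general $(X,L)$ of square 2, the system $|L|$ is base-point-free and defines a map of degree 2 onto its image, with covering involution $\tau$. For K3 surfaces this map is the double cover of the plane.

In divisibility 2 the conjecture fails, because every section of $L$ vanishes on $F_-$. In divisibility 1, O'Grady's examples in dimensions 4, 6 and 8 prove it for $n\le4$, given the irreducibility of the moduli space. To my knowledge no case with $n\ge5$ was known.

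**Theorem A.** *Let $(X,L)$ be a general polarized manifold of $K3^{[n]}$-type, of square 2 and divisibility 1.*

1. *The system $|L|$ is base-point-free and maps $X$ with degree 2 onto a variety $Y\subset\mathbb P^{n(n+3)/2}$. The induced map $X/\tau\to Y$ is the normalization.*
2. *If $n\geq3$, then $Y$ is not normal.*

### Very ampleness

For $K3^{[n]}$-type, square $2d$ and divisibility 1, the general polarization was known to be very ample when $d\ge n+1$ [D, Cor. 3.9]. The case $n=d=2$ is covered by [RRS]. For $\mathrm{Kum}^n$-type and divisibility 1, Varesco [V] proved generic base-point-freeness for all $n$ and $d$. Pilastro [P] treats higher divisibility, with bounds on $d$ that grow with $n$. In divisibility 1 we obtain the sharp statement, which does not depend on $n$.

**Theorem B.** *Let $(X,L)$ be a general polarized manifold of divisibility 1.*

1. *If $X$ is of $K3^{[n]}$-type, then $L$ is very ample if and only if $q(L)\ge4$.*
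2. *If $X$ is of $\mathrm{Kum}^n$-type, then $L$ is very ample.*

### The fixed locus

Flapan, Macrì, O'Grady and Saccà proved that $\omega_{F_-}\cong L^{-3}|_{F_-}$. They conjectured that $F_+$ is of general type in both divisibilities, and more precisely that its canonical class is a positive rational multiple of $\lambda$ [FMOS2, §§1.2–1.3]. This was known for K3 surfaces and for $n=2$. They proved it for $n=4$ in divisibility 2.

**Theorem C.** *For every polarized manifold $(X,L)$ of $K3^{[n]}$-type with $q(L)=2$, of either divisibility,*
$$c_1(\omega_{F_+})=3\lambda|_{F_+}\quad\text{in }H^2(F_+,\mathbb Q).$$
*In particular $\omega_{F_+}$ is ample.*

### Method

Varesco [V] proves base-point-freeness by specializing $L$ to a non-ample bundle pulled back from a symmetric product, where sections can be written down. That bundle contracts a divisor, so it seems to say little about separating points. We therefore take the singular symmetric product itself as the special fibre. This gives Theorem B.

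For Theorem A the special map has degree $2^n$. We show that if the nearby maps had degree greater than 2, a singularity of the symmetric product would persist in the nearby fibres, which are smooth. Specializations to other singular symplectic varieties appear in [FMOS1, FMOS2].

For Theorem C we specialize instead to a moduli space of vector bundles on which $\tau$ is one of Mukai's reflections, studied in [OG, §4.2]. Theorem A(2) is deduced from Theorem C.

Besides the results already quoted, we use the following.

* **Irreducibility.** For fixed $n$ and square, the moduli space is irreducible, when nonempty, for $K3^{[n]}$-type in divisibility 1 or 2 [A, D], and for $\mathrm{Kum}^n$-type in divisibility 1 [On, V].
* **Openness** [OG, §3]. The involution $\tau$ extends over small deformations of $(X,L)$. If the conclusion of Theorem A(1) holds for one polarized pair, it holds for the general pair in the same component.

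## 2. Symmetric products as special fibres

We call a map an *immersion* at a point if it is surjective on analytic local rings there.

Let $X_0$ be a projective hyperkähler manifold, and let $\rho:X_0\to Z_0$ be a birational morphism onto a normal projective variety. Let $A$ be an ample, globally generated line bundle on $Z_0$, and let $\varphi:Z_0\to\mathbb P^N$ be given by $|A|$. Put $L_0=\rho^*A$.

**Lemma 2.1.** *There are a disc $\Delta$, a normal irreducible complex space $\mathcal Z$ with a flat proper map $t:\mathcal Z\to\Delta$, and a finite map $G:\mathcal Z\to\mathbb P^N\times\Delta$ over $\Delta$, with the following properties.*

1. *The scheme-theoretic fibre of $G$ over $0$ is $\varphi:Z_0\to\mathbb P^N$.*
2. *For $s\ne0$, the fibre $Z_s$ is smooth and $L_s=G_s^*\mathcal O(1)$ is ample. The pair $(Z_s,L_s)$ is a deformation of $(X_0,L_0)$, and $G_s$ is given by $|L_s|$.*
3. *If $\varphi$ is an immersion at $z\in Z_0$, so is $G$. If $\varphi$ is a closed embedding, so is $G_s$ for small $s$.*

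*Proof.* Choose a disc through the origin of $\mathrm{Def}(X_0,L_0)$ whose very general point has Picard number one. Let $(\mathcal X,\mathcal L)\to\Delta$ be the resulting family.

By Kawamata–Viehweg vanishing, $H^i(X_0,L_0^m)=0$ for $i,m>0$. Hence every section of $L_0^m$ extends to a neighbourhood of $X_0$, and $h^0(\mathcal L|_{X_s})$ is constant near $0$. After shrinking $\Delta$, the complete linear systems define a morphism $\Phi:\mathcal X\to\mathbb P^N\times\Delta$. Let
$$\mathcal X\to\mathcal Z\xrightarrow{G}\mathbb P^N\times\Delta$$
be its Stein factorization. The space $\mathcal Z$ is normal and irreducible, hence flat over $\Delta$.

Restriction to $X_0$ gives an injection
$$\Phi_*\mathcal O_{\mathcal X}/t\,\Phi_*\mathcal O_{\mathcal X}\hookrightarrow \Phi_{*}\mathcal O_{X_0}=\varphi_*\mathcal O_{Z_0}.$$
It is surjective, because $\varphi_*\mathcal O_{Z_0}(m)$ is globally generated for large $m$ and its sections extend. This proves (1).

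The set of $s$ for which $\Phi_s$ is not finite is analytic and contains no point of Picard number one. After shrinking, it is contained in $\{0\}$. Then $\mathcal X\to\mathcal Z$ is an isomorphism over $\Delta\setminus\{0\}$, which proves (2).

If $\varphi$ is an immersion at $z$, the maximal ideal of $\mathcal O_{\mathcal Z,z}$ is generated by $t$ and functions from $\mathbb P^N$. So $G$ is an immersion at $z$. If $\varphi$ is a closed embedding, the cokernel of $\mathcal O_{\mathbb P^N\times\Delta}\to G_*\mathcal O_{\mathcal Z}$ vanishes along $t=0$ by Nakayama's lemma. Its support is proper over $\Delta$, so it vanishes for small $t$. ∎

For a line bundle $h$ on a projective variety $S$, let $h^{(n)}$ be the descent of $h^{\boxtimes n}$ to the symmetric product $S^{(n)}$. Its space of sections is $\operatorname{Sym}^nH^0(S,h)$. We recall the classical Chow embedding.

**Lemma 2.2.** *If $h$ is very ample, so is $h^{(n)}$.*

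*Proof.* For $\sigma\in H^0(h)$, the section $\sigma^{\boxtimes n}$ is nonzero exactly on the affine open set $\{\sigma\neq0\}^{(n)}$. These sets cover $S^{(n)}$. Let $y_1,\dots,y_k$ be the affine coordinates on $\{\sigma\ne0\}$ given by $|h|$. The coefficients of the polynomial in $u$
$$\prod_{i=1}^n\Big(1+\sum_j u_jy_j(x_i)\Big)$$
are quotients of sections of $h^{(n)}$ by $\sigma^{\boxtimes n}$. Taking the formal logarithm shows that the algebra they generate contains all power sums $\sum_i y^\alpha(x_i)$. In characteristic zero these power sums generate the ring of symmetric functions. ∎

## 3. Proof of Theorem A(1)

Let $p:S\to\mathbb P^2$ be a double cover branched along a smooth sextic. Let $\iota$ be its involution and $h=p^*\mathcal O(1)$. Apply Lemma 2.1 to the Hilbert–Chow morphism $S^{[n]}\to Z_0=S^{(n)}$ and $A=h^{(n)}$. The bundle $L_0$ has square 2 and divisibility 1.

Since $H^0(S,h)=H^0(\mathbb P^2,\mathcal O(1))$, the map $\varphi$ is the composition
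$$S^{(n)}\xrightarrow{p^{(n)}}Y_0:=(\mathbb P^2)^{(n)}\hookrightarrow\mathbb P^N,\qquad N=\tbinom{n+2}{2}-1.$$
The second map is a closed embedding by Lemma 2.2.

Let $\mathcal W$ be the normalization of $G(\mathcal Z)$. Then $G$ factors through a finite surjection $g:\mathcal Z\to\mathcal W$. Let $e$ be its degree. Outside a nowhere dense analytic subset of $G(\mathcal Z)$, the fibres of $G$ have $e$ points. So $G_s$ has degree $e$ onto its image for some $s\ne0$. Since $\tau$ acts trivially on $|L_s|$, we have $e\ge2$.

By openness and irreducibility, it suffices to prove $e\le2$.

**Step 1. If $\varphi$ is an immersion at $z\in Z_0$, then $g$ is a local isomorphism at $z$.**

By Lemma 2.1(3), the map $\mathcal O_{\mathcal W,g(z)}\to\mathcal O_{\mathcal Z,z}$ is surjective. Both rings are domains of dimension $2n+1$, so it is bijective.

**Step 2. The identifications made by $g$ on the special fibre.**

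Give $W_0=g(Z_0)$ its reduced structure. It is finite over $Y_0$, hence a projective variety. Step 1 applies at every preimage of a general point of $W_0$. Therefore $Z_0\to W_0$ has degree $e$.

The extension $\mathbb C(S^n)/\mathbb C(Y_0)$ is Galois with group $(\mathbb Z/2)^n\rtimes\mathfrak S_n$, where $(\mathbb Z/2)^n$ acts by $\iota$ on the factors. The subfield $\mathbb C(Z_0)$ corresponds to $\mathfrak S_n$. So $\mathbb C(W_0)$ corresponds to $\Gamma\rtimes\mathfrak S_n$, for an $\mathfrak S_n$-invariant subgroup $\Gamma\subset(\mathbb Z/2)^n$ of order $e$. The morphism $S^n\to W_0$ is $\Gamma$-invariant.

Suppose that $e>2$. Then $\Gamma$ contains a vector $u$ with $u_i\ne u_j$ for some $i,j$. The vector $u+(ij)u$ has exactly two nonzero entries, so $\Gamma$ contains all such vectors. If $n=2$, then $\Gamma$ is the whole group.

Choose $x,x_3,\dots,x_n\in S$ with distinct images in $\mathbb P^2$, none on the branch curve. Define two points of $S^{(n)}$:
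$$Q=2x+x_3+\dots+x_n,\qquad P=x+\iota x+\iota x_3+x_4+\dots+x_n.$$
For $n=2$ this means $Q=2x$ and $P=x+\iota x$. By $\Gamma$-invariance, $g(P)=g(Q)$. Call this point $w$, and let $y$ be its image in $Y_0$.

**Step 3. The germ of $\mathcal W$ at $w$, computed from $Q$.**

The map $(Z_0,Q)\to(Y_0,y)$ is an isomorphism of germs. By Step 1, $g$ identifies $(\mathcal Z,Q)$ with $(\mathcal W,w)$ over $\Delta$. Writing $R=\mathcal O_{\mathcal W,w}$, we obtain two facts:

* **(a)** The map to $\mathbb P^N$ identifies $R/tR$ with $\mathcal O_{Y_0,y}$.
* **(b)** Near $w$, the fibres of $\mathcal W\to\Delta$ over $s\ne0$ are smooth.

**Step 4. The same germ, computed from $P$.**

Put $R'=\mathcal O_{\mathcal Z,P}$. The cycle $P$ is reduced, so $Z_0$ is smooth at $P$. Thus $R'$ is regular and $t$ is part of a coordinate system. The map $R\to R'$ is finite. It is injective because $R$ is a domain of the same dimension as $R'$.

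By (a), the map $R/tR\to R'/tR'$ is induced by the quotient
$$U\times U\times U_3\times\dots\times U_n\longrightarrow U^{(2)}\times U_3\times\dots\times U_n,$$
where $U$ and $U_i$ are the germs of $\mathbb P^2$ at $p(x)$ and $p(x_i)$. Let $\sigma_0$ be the involution exchanging the first two factors.

The ideal $tR$ is prime, so $R_{(t)}$ is a discrete valuation ring. The module $R'\otimes_RR_{(t)}$ is finite and torsion-free, hence free. Reducing modulo $t$ shows that its rank is 2. So $\operatorname{Frac}R'/\operatorname{Frac}R$ is a quadratic extension.

Both rings are normal. Hence the Galois involution $\sigma$ preserves $R'$, and $R=(R')^\sigma$. It fixes $t$. Taking invariants is exact, so $(R'/tR')^\sigma=R/tR$, and therefore $\sigma$ reduces to $\sigma_0$ modulo $t$.

Choose coordinates on $(Z_0,P)$ that are eigenfunctions of $\sigma_0$, and lift them to eigenfunctions $z_1,\dots,z_{2n}$ of $\sigma$. In the coordinates $z_1,\dots,z_{2n},t$, the involution $\sigma$ changes the sign of exactly two of the $z_i$. Hence, as germs over $\Delta$,
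$$(\mathcal W,w)\cong(\mathbb C^2/\pm1)\times\mathbb C^{2n-2}\times\Delta.$$
Every fibre is singular, contradicting (b). So $e=2$. ∎

## 4. Proof of Theorem B

Very ampleness is Zariski open in families of polarized hyperkähler manifolds. By irreducibility, one very ample example for each $n$ and each square suffices.

**$K3^{[n]}$-type.** For $d\ge2$, take a K3 surface $S$ with a primitive very ample bundle $h$ of square $2d$. Apply Lemmas 2.1 and 2.2 to $S^{[n]}\to S^{(n)}$ and $h^{(n)}$. This gives a very ample polarization of square $2d$ and divisibility 1. For $d=1$, the bundle $L$ is not very ample because $\tau$ acts trivially on $|L|$.

**$\mathrm{Kum}^n$-type.** Let $T=\mathbb C^2/\Lambda$ be an abelian surface whose Néron–Severi group is generated by an ample bundle $h$ of square $2d$. Put $m=n+1$ and
$$Z_0=\Big\{(a_i)\in T^m:\sum a_i=0\Big\}\Big/\mathfrak S_m\subset T^{(m)},\qquad A=h^{(m)}|_{Z_0}.$$
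The pullback of $A$ to $\mathrm{Kum}^n(T)$ is primitive, of square $2d$ and divisibility 1. By Lemma 2.1 it remains to prove the following.

**Proposition 4.1.** *The bundle $A$ is very ample.*

The sections used below are Varesco's [V, §3]. For $d=1$ this projective model of $Z_0$ is studied in [ABGR], and I claim no novelty for that case of the proposition.

*Proof.* Every $D\in|h|$ is integral, because $h$ generates the Néron–Severi group. The finite group of translations preserving $h$ acts faithfully on $|h|$, because the commutator pairing of the theta group is nondegenerate. So we can choose $D$ whose translates $D-a$, for $a\in T$, are pairwise distinct.

Let $\theta$ be a canonical theta function defining $D$. For $x\in\mathbb C^2$, put
$$s_x(a_1,\dots,a_m)=\prod_i\theta(x+a_i),\qquad a_i\in\mathbb C^2,\quad\sum a_i=0.$$
Translate $(a_i)$ by $(\ell_i)\in\Lambda^m$ with $\sum\ell_i=0$. The factor of automorphy depends on $x$ only through $\exp(\pi H(x,\sum\ell_i))=1$, where $H$ is the Hermitian form of $h$. Thus every $s_x$ is a section of $A$.

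At a fixed cycle $z=\sum[a_i]$, the function $x\mapsto s_x(z)$ defines the divisor $\sum(D-a_i)$ on $T$. This divisor determines $z$. Hence $A$ is globally generated and its map $\varphi$ is injective.

We now separate tangent vectors. Let $b_1,\dots,b_k$ be the distinct points of $z$, and choose lifts to $\mathbb C^2$, denoted by the same letters. For $f$ holomorphic near $\{b_1,\dots,b_k\}$, define a function near $z$ by $\operatorname{Tr}f(\sum[a_i])=\sum f(a_i)$.

Let $\xi$ be a Zariski tangent vector of $Z_0$ at $z$. Symmetric functions vanishing to sufficiently high order lie in $\mathfrak m_z^2$. So there are polynomials $P_j$ in two variables, without constant term, such that
$$\xi(\operatorname{Tr}f)=\sum_j\big(P_j(\partial)f\big)(b_j)\quad\text{for all }f.$$
Power sums generate $\mathfrak m_z$, so $\xi=0$ if all $P_j$ vanish.

Suppose $d\varphi(\xi)=0$. For general $x$ and $x'$, the function $\log(s_x/s_{x'})$ equals $\operatorname{Tr}\big(\log\theta(x+\cdot)-\log\theta(x'+\cdot)\big)$ up to a constant. Therefore the meromorphic function
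$$x\longmapsto\sum_j\big(P_j(\partial)\log\theta\big)(x+b_j)$$
is constant. Its $j$-th term is holomorphic away from $D-b_j$. These curves are distinct and irreducible, so no term has a pole.

If $P_j$ has degree $\nu\ge1$ and top-degree part $P$, then
$$P_j(\partial)\log\theta=(-1)^{\nu-1}(\nu-1)!\,\frac{P(\partial_1\theta,\partial_2\theta)}{\theta^\nu}+\text{terms with poles of lower order}.$$
So $P(\partial_1\theta,\partial_2\theta)$ vanishes on $D$. The tangent direction of $D$ is then constant, and $D$ is a translate of an elliptic curve. This contradicts ampleness. Hence all $P_j$ vanish and $\xi=0$. ∎

## 5. Proof of Theorem C

Let $\gamma\in\{1,2\}$ be the divisibility. Since $\tau$ extends over deformations of $(X,L)$, the fixed loci form smooth proper families. An equality $c_1(\omega_F)=\pm3\lambda|_F$ on a fixed component $F$ is preserved in such a family. The component $F_-$ always satisfies it with the minus sign [FMOS2]. By irreducibility, it is therefore enough to prove the theorem for one pair $(X,L)$ for each $n$ and $\gamma$.

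### 5.1. A moduli space of vector bundles

Choose a prime $r>n+3$. Choose a K3 surface $S$ with $\operatorname{Pic}S=\mathbb Zh$, where $h$ is ample and the class $c=\gamma h$ satisfies
$$c^2=2(r^2+n-1).$$
This is possible for $\gamma=2$ because then $4\mid n$. In this section stability means slope stability, and a sheaf of rank $k$ with $c_1=jh$ has slope $j/k$.

We use the Mukai pairing $\langle x,y\rangle=x_1y_1-x_0y_2-x_2y_0$, and Mukai's inequality $v(E)^2\ge-2$ for stable sheaves. Put $v=(r,c,r)$, so that $v^2=2n-2$.

Since $r$ is prime to $c\cdot h$, semistable sheaves with Mukai vector $v$ are stable, and their moduli space $M$ carries a universal sheaf $\mathcal E$ [HL, §4.6]. The space $M$ is a projective manifold of $K3^{[n]}$-type [Y].

**Lemma 5.1.** *Every $E\in M$ is locally free and globally generated, with $H^1(E)=H^2(E)=0$. Put $V=H^0(E)$ and $K=\ker(V\otimes\mathcal O\to E)$. Then $E':=K^\vee$ belongs to $M$, and canonically $H^0(E')=V^\vee$ and $E''=E$.*

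*Proof.* The stable sheaf $E^{\vee\vee}$ has vector $(r,c,r+k)$ with $k\ge0$. Its square is $2n-2-2rk\ge-2$, so $k=0$ and $E$ is locally free. Stability gives $H^2(E)=0$. We need two observations.

*(i) A semistable sheaf $B$ with $c_1(B)=c$ has $v(B)^2\ge-8$.* If $B$ is not stable, then $\gamma=2$, and $B$ is an extension of two stable sheaves $B_1,B_2$ of equal rank with $c_1=h$. In that case $v(B)^2=2v(B_1)^2+2v(B_2)^2\geq-8$.

*(ii) If $E_1$ is stable of rank $r$ with $c_1=c$, every nonsplit extension $0\to\mathcal O\to B\to E_1\to0$ is semistable.* Suppose $B_1\subset B$ has rank $k\le r$ and slope $j/k>\gamma/(r+1)$. Its image in $E_1$ is nonzero and has slope at least $j/k$, so $j/k\le\gamma/r$. Since $r$ is odd, these inequalities force $(j,k)=(\gamma,r)$. Thus $B_1$ maps isomorphically onto a subsheaf of finite colength in $E_1$. The extension splits over this subsheaf. As $\operatorname{Ext}^1(E_1/B_1,\mathcal O)=0$, it splits over $E_1$, a contradiction.

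If $H^1(E)\ne0$, then Serre duality and (ii) give a semistable sheaf with vector $(r+1,c,r+1)$. Its square is $2n-4-4r<-8$, contradicting (i).

If $E$ is not globally generated, some surjection $E\to\mathbb C_x$ kills all sections. Its kernel $E_1$ is stable with $H^1(E_1)\ne0$. Now (ii) gives a semistable sheaf with vector $(r+1,c,r)$. Its square is $2n-2-2r<-8$, again a contradiction.

So $\dim V=2r$ and $H^0(K)=H^1(K)=0$. The exact sequence
$$0\to E^\vee\to V^\vee\otimes\mathcal O\to E'\to0$$
shows that $E'$ is globally generated, $v(E')=v$, $H^0(E')=V^\vee$ and $E''=E$. Also $H^1(E')=0$ and $\operatorname{Hom}(E',\mathcal O)=0$.

It remains to prove that $E'$ is stable. A globally generated torsion-free sheaf with $c_1=0$ is trivial. Hence every nonzero torsion-free quotient of $E'$ has $c_1=jh$ with $j\ge1$. This proves stability if $\gamma=1$.

Suppose that $\gamma=2$ and $E'$ is unstable. Let $B$ be its maximal destabilizing subsheaf and $Q=E'/B$. Then $c_1(B)=c_1(Q)=h$, and $Q$ has rank $k\ge(r+1)/2$. By the preceding paragraph, $Q$ is stable. Since $H^1(E')=H^2(B)=0$, we have $H^1(Q)=0$, and also $H^2(Q)=0$. So $v(Q)=(k,h,l)$, where $l$ is the rank of the reflexive sheaf
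$$K_Q=\ker(H^0(Q)\otimes\mathcal O\to Q).$$

The nonzero map $V^\vee\otimes\mathcal O\to H^0(Q)\otimes\mathcal O$ cannot factor through $E'$. It therefore induces a nonzero map $E^\vee\to K_Q$. Let $I$ be its image. As a subsheaf of a trivial bundle, $I$ has $c_1(I)=jh$ with $j\le0$. If $j=0$, then $I^{\vee\vee}\subset K_Q$ is trivial, contradicting $H^0(K_Q)=0$. So $j\le-1$, and stability of $E^\vee$ gives $\operatorname{rk}I\ge r/2$.

Thus $l\ge(r+1)/2$, and
$$v(Q)^2=h^2-2kl\le\frac{r^2+n-1-(r+1)^2}{2}<-2.$$
This contradicts Mukai's inequality. ∎

Let $\pi:S\times M\to M$ be the projection and $\mathcal V=\pi_*\mathcal E$. The construction works in families. It gives a bundle $\mathcal E'$ on $S\times M$ and an involution $\tau:E\mapsto E'$ of $M$.

### 5.2. The polarization

Let $\eta\in H^4(S)$ be the class of a point, so that $\mathrm{td}_S=1+2\eta$. Write the component of $\operatorname{ch}(\mathcal E)\sqrt{\mathrm{td}_S}$ in $H^*(S)\otimes H^2(M)$ as
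$$1\otimes a+\beta+\eta\otimes b,\qquad\beta\in H^2(S)\otimes H^2(M).$$
For a point $o\in S$, put $\mathcal E_o=\mathcal E|_{\{o\}\times M}$. Then
$$c_1(\mathcal E_o)=a,\qquad\pi_*\operatorname{ch}_3(\mathcal E)=b-a,\qquad c_1(\mathcal V)=a+b.\tag{1}$$
The Mukai map
$$\vartheta:v^\perp\to H^2(M,\mathbb Z),\qquad\vartheta(x)=x_2a+x_0b-x_1\cdot\beta,$$
is an isometry and does not depend on the choice of universal sheaf [Y].

In K-theory, $\mathcal E'=\pi^*\mathcal V^\vee-\mathcal E^\vee$. Replacing $\mathcal E$ by $\mathcal E'$ therefore replaces $(a,\beta,b)$ by $(-b,-\beta,-a)$. Hence $\tau^*\vartheta(x)=\vartheta(-x_2,-x_1,-x_0)$. This says that $\tau^*\alpha=-\alpha+q(\alpha,\lambda)\lambda$, where
$$\lambda:=\vartheta(-1,0,1)=a-b,\qquad q(\lambda)=2,\qquad q(\vartheta(x),\lambda)=x_2-x_0.$$

Averaging an ample class under $\tau$ shows that $\lambda$ or $-\lambda$ is ample. The Donaldson class $\vartheta(0,rh,c\cdot h)$ is nef [HL, §8.2], and its pairing with $\lambda$ is $c\cdot h>0$. So $\lambda$ is ample.

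A vector $x$ lies in $v^\perp$ exactly when $x_1\cdot c=r(x_0+x_2)$. Since $H^2(S,\mathbb Z)$ is unimodular and $r$ is odd, the pairs $(x_0,x_2)$ that occur are those with $\gamma\mid x_0+x_2$. So $\lambda$ has divisibility $\gamma$.

Thus $L=\det\mathcal E_o\otimes\det\mathcal E'_o$, whose class is $\lambda$, is a polarization of square 2 and divisibility $\gamma$. Its involution is $\tau$.

### 5.3. The tangent bundle of a fixed component

Let $F$ be a connected component of the fixed locus. On $S\times F$ we have $\mathcal E'\cong\mathcal E\otimes\pi^*\ell$ for a line bundle $\ell$ on $F$. Consequently, on $F$,
$$\mathcal V^\vee\cong\mathcal V\otimes\ell,\qquad r\,c_1(\ell)=-(a+b).\tag{2}$$

For $E\in F$, an isomorphism $u:E\to E'$ induces an isomorphism $\omega:V\to V^\vee$ on sections. We regard $\omega$ as a nondegenerate bilinear form on $V$. It vanishes on $K\otimes K$. Conversely, a bilinear form on $V$ vanishing on $K\otimes K$ induces a map $E\to E'$, and is determined by that map. Since $\operatorname{Hom}(E,E')=\mathbb C$, it follows that
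$$\omega^T=\varepsilon\omega,\qquad\varepsilon=\pm1.$$
The sign $\varepsilon$ is constant on $F$.

**Proposition 5.2.** *We have $c_1(T_F)=3\varepsilon\lambda|_F$ in $H^2(F,\mathbb Q)$.*

*Proof.* Apply $\operatorname{Hom}(-,E)$ to $0\to K\to V\otimes\mathcal O\to E\to0$. In families this gives
$$0\to\mathcal O_M\to\mathcal End\,\mathcal V\to\pi_*(\mathcal E'\otimes\mathcal E)\to T_M\to0,\tag{3}$$
together with
$$R^1\pi_*(\mathcal E'\otimes\mathcal E)\cong R^2\pi_*\mathcal End\,\mathcal E\cong\mathcal O_M,\qquad R^2\pi_*(\mathcal E'\otimes\mathcal E)=0.$$
These direct images are locally free and commute with base change. Write $\pi_!$ for their alternating sum. Since $c_1(T_M)=0$, we get
$$c_1\big(\pi_!(\mathcal E'\otimes\mathcal E)\big)=0.\tag{4}$$

Fix $E\in F$, and let $f:S\to\operatorname{Gr}(r,V)$ send $x$ to $K_x$. The space $H^0(E'\otimes E)=\operatorname{Hom}(K,E)$ parametrizes first-order deformations of $f$. The last map in (3) takes such a deformation to the induced deformation of the quotient bundle $E$.

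Orthogonal complement with respect to $\omega$ is an involution of the Grassmannian that fixes $f$. It induces $\tau$ on deformations of $E$, because $(V\otimes\mathcal O)/K_1^\perp\cong K_1^\vee$ for every deformation $K_1$ of $K$. Its differential sends $\phi\in\operatorname{Hom}(K,E)$ to the map $\phi'$ determined by
$$\omega(\phi k,k')+\omega(k,\phi'k')=0.$$
Under the identification $E'\otimes E\cong E\otimes E$, this differential is $-\varepsilon$ times the exchange of factors.

Let the involution act by the same rule on $\operatorname{End}V\cong V\otimes V$. Then (3) is equivariant at $E$, and the identity of $V$ is anti-invariant.

Put $\mathbb S=\operatorname{Sym}^2$ if $\varepsilon=-1$, and $\mathbb S=\bigwedge^2$ if $\varepsilon=1$. Taking invariants in (3) along $F$ gives
$$0\to\mathbb S\mathcal V\otimes\ell\to\pi_*(\mathbb S\mathcal E)\otimes\ell\to T_F\to0.$$
The first term is self-dual by (2), so its rational first Chern class vanishes. The sheaf $R^1\pi_*(\mathbb S\mathcal E)\otimes\ell$ is a direct summand of $\mathcal O_F$, and $R^2\pi_*(\mathbb S\mathcal E)=0$. Therefore
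$$c_1(T_F)=c_1\big(\pi_!(\mathbb S\mathcal E)\otimes\ell\big).$$

Let $\psi$ multiply $\operatorname{ch}_k$ by $2^k$. Then
$$\operatorname{ch}(\mathbb S\mathcal E)=\tfrac12\big(\operatorname{ch}(\mathcal E)^2-\varepsilon\,\psi\operatorname{ch}(\mathcal E)\big).$$
Apply Grothendieck–Riemann–Roch. By (4), the first summand contributes zero to $c_1(T_F)$.

For the second summand, note that $\operatorname{ch}(E)=(r,c,0)$. So $\pi_*(\psi\operatorname{ch}(\mathcal E)\,\mathrm{td}_S)$ has degree-zero part $2r$. By (1), its part in $H^2$ is $8(b-a)+4a$. After multiplying by $\operatorname{ch}(\ell)$ and using (2), the part in $H^2$ becomes
$$8(b-a)+4a-2(a+b)=-6\lambda.$$
Hence $c_1(T_F)=-\frac\varepsilon2(-6\lambda)=3\varepsilon\lambda$. ∎

### 5.4. The sign

It remains to show that $\varepsilon=-1$ on $F_+$.

Suppose $\gamma=1$. If $\varepsilon=1$, then $f$ maps $S$ into one of the two families of maximal isotropic subspaces of a quadratic space of dimension $2r$. On each family the Plücker bundle is the square of the spinor line bundle. Then $\det E=h$ is divisible by 2, which is false. So $\varepsilon=-1$.

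Suppose $\gamma=2$. Since $\omega_{F_-}\cong L^{-3}|_{F_-}$, Proposition 5.2 gives $\varepsilon=1$ on $F_-$. We show that the two components have opposite signs.

The fibre of $L$ at $E$ is $\det E_o\otimes\det E'_o$. Exchanging the factors and using $E''=E$ defines a lift of $\tau$ to $L$.

At a fixed point, $u:E\to E'$ induces an isomorphism $u':E'\to E''=E$. On sections, $u'$ is the inverse transpose of $\omega$, which is $\varepsilon\omega^{-1}$. So $u'=\varepsilon u^{-1}$. The fibres of $L$ at $E$ and $E'$ are identified by $\det u_o\otimes\det u'_o$, and this map is $\varepsilon^r$ times the exchange of factors. Since $r$ is odd, our lift acts on the fibre by $\varepsilon$.

Any two lifts of $\tau$ differ by a constant. The lift defining $F_\pm$ acts with opposite signs on the two components, so ours does too. Thus $\varepsilon=-1$ on $F_+$, and Theorem C follows from Proposition 5.2. ∎

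## 6. Proof of Theorem A(2)

The link between the behaviour of $|L|$ along $F=F_+$ and the canonical class of $F$ was observed in [FMOS2, §6].

Suppose $Y$ is normal. By Theorem A(1), the quotient $X/\tau$ then embeds in $\mathbb P^N$, where $N=n+\binom{n+1}2$.

Along $F$, the quotient is locally $\mathbb C^n\times(\mathbb C^n/\pm1)$. The conormal bundle of the Lagrangian $F\subset X$ is $T_F$. So there is an exact sequence of vector bundles
$$0\to\operatorname{Sym}^2T_F\to\Omega_{X/\tau}|_F\to\Omega_F\to0.$$
The middle term has rank $N$, so the surjection $\Omega_{\mathbb P^N}|_F\to\Omega_{X/\tau}|_F$ is an isomorphism. Taking first Chern classes gives
$$n\,c_1(\omega_F)=\tbinom{n+2}2\lambda|_F.$$
By Theorem C, $3n=\binom{n+2}2$, that is, $(n-1)(n-2)=0$. Hence $Y$ is not normal for $n\ge3$. ∎
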